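# Fano varieties of bounded index are bounded in large characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that klt Fano varieties of dimension $n$ and Cartier index $I$ form a bounded family in characteristic $p>p_0(n,I)$. In particular, the Kollár–Miyaoka–Mori boundedness theorem for smooth Fano varieties holds in every dimension once the characteristic is large in terms of the dimension. Such smooth Fano varieties lift to characteristic zero, are Frobenius split, and are separably rationally connected.

## 1. Introduction

A *Fano variety* is a normal projective variety $X$ over an algebraically closed field such that $-K_X$ is $\mathbb Q$-Cartier and ample. It is *klt* if every prime divisor over $X$ has positive log discrepancy.

**Known results.** In characteristic zero, smooth Fano varieties of a given dimension are bounded, by Kollár–Miyaoka–Mori [KMM], following work of Campana and Nadel. Hacon–McKernan–Xu [HMX] proved Batyrev's conjecture, which is the same statement for klt Fano varieties of bounded Cartier index. Birkar [Bi] proved the more general Borisov–Alexeev–Borisov (BAB) conjecture.

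In positive characteristic the general results stop at dimension three.

- Alexeev [Al] proved BAB for surfaces.
- Tanaka classified smooth Fano threefolds in every characteristic (see [Ta]). Kawakami–Tanaka [KT] proved their liftability and vanishing theorems.
- J. Liu [Li] recently proved BAB for threefolds in large characteristic. See also X. Jiang [Ji].

To my knowledge, for $n\ge4$ neither boundedness nor a bound on $(-K_X)^n$ was known for smooth Fano $n$-folds in any positive characteristic.

**Theorem 1.1.** *For all positive integers $n,I$ there are integers $p_0,m_0,v_0$ with the following property. Let $X$ be an $n$-dimensional klt Fano variety over an algebraically closed field of characteristic $p>p_0$, with $IK_X$ Cartier. Then $-m_0K_X$ is very ample and $(-K_X)^n\le v_0$. In particular, all such $X$ are geometric fibres of one projective family of finite type over $\mathbb Z$.*

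**Corollary 1.2.** *For every $n$ there is $p(n)$ such that every smooth Fano $n$-fold over an algebraically closed field $\Bbbk$ of characteristic $p>p(n)$ lifts to $W(\Bbbk)$, is Frobenius split, is separably rationally connected, and satisfies Kodaira–Akizuki–Nakano vanishing.*

Both statements are new for $n\geq4$. The corollary needs a bound on $p$ depending on $n$, by Totaro's examples [To]. Our $p_0$ is not effective. We do not treat small primes, or $\epsilon$-lc Fano varieties of unbounded index.

**Method.** Hacon and Jiang [HJ] found a way to work without BAB. A Fano variety of large volume is covered by subvarieties that retain all but a small fraction of its Fujita invariant, and a gap theorem forbids a small loss.

We follow this plan. Their subvarieties are non-klt centres, controlled by subadjunction, which is unavailable in characteristic $p$. We use instead the leaves of the Harder–Narasimhan filtration of $T_X$. Section 3 shows that these leaves are algebraic of bounded degree. If the volume were large, one such family of leaves would carry all but a small fraction of the anticanonical degree. The gap theorem, Theorem 7.2, forbids this. Resolution and the minimal model program are used only in characteristic zero.

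Several other ideas are borrowed. The count in Section 3 is modelled on the algebraicity criteria of Bost, Bogomolov–McQuillan and Campana–Păun (see [CP]), and on the volume estimates of Ran–Clemens [RC]. Iterated quotients by positive foliations appear in Shen's work [Sh]. The spaces $U_m$ in Section 5 are a global form of test ideals. Lemma 6.2 is a qualitative form of a discrepancy estimate of Jiao [Jo], refined by Bie–Du–Yu [BDY]. Section 9 proves it by their projection method.

**Notation.** Throughout, $X$ is as in Theorem 1.1, over a field $\Bbbk$. We put $K=\Bbbk(X)$ and $H=-K_X$. The letter $q$ denotes a power of $p$.

## 2. Slopes and inseparable quotients

A field $K'$ with $K^q\subset K'\subset K$ defines a normal variety $X'$ and a finite homeomorphism $\pi:X\to X'$. When working with sheaves we ignore closed subsets of codimension at least two. Thus these varieties are smooth, these maps are flat, and torsion-free sheaves are locally free. For a sheaf $E$ on $X'$ put
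$$\deg E=\frac{\pi^*c_1(E)\cdot H^{n-1}}{H^n},\qquad \mu(E)=\frac{\deg E}{\operatorname{rk}E}.$$
In particular $\deg T_X=1$. We often omit pullbacks to $X$ from the notation.

For $e\gg0$, the Harder–Narasimhan quotients of the Frobenius pullback $\mathrm{Fr}^{e*}E$ are strongly semistable [La, Theorem 2.7]. Tensor products of strongly semistable sheaves are strongly semistable (Ramanan–Ramanathan; see [La, Theorem 6.1]). Nef polarizations are allowed in these results, so they apply to normal varieties by passing to a smooth separable alteration.

Divide the slopes of these quotients by $p^e$ and repeat each according to rank. This gives the *strong slopes*
$$\lambda_{\max}(E)=\lambda_1(E)\ge\lambda_2(E)\ge\dots\ge\lambda_{\min}(E).$$
They do not change under pullback to $X$. A nonzero map $E\to E'$ forces $\lambda_{\min}(E)\le\lambda_{\max}(E')$. A generically surjective map forces $\lambda_{\min}(E)\le\lambda_{\min}(E')$.

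We also use the following standard facts. See [Ek] for quotients by foliations.

**(F1)** Suppose $E$ is filtered, and list the strong slopes of all graded pieces. A subsheaf of rank $s$ has degree at most the sum of the $s$ largest entries. A quotient of rank $s$ has degree at least the sum of the $s$ smallest entries.

**(F2)** A *foliation* is a saturated subsheaf $F\subset T_{X'}$ closed under brackets and $p$-th powers. For the quotient $\rho:X'\to X''$ there is an exact sequence
$$0\to T_{X'}/F\to\rho^*T_{X''}\to\mathrm{Fr}^*F\to0.$$
The first term is the pullback of the foliation of derivations on $X''$ that kill $K'^p$.

**(F3)** The powers of the diagonal ideal filter $\rho^*\rho_*E$ with pieces $E\otimes T^a(F^\vee)$. Here $T^\bullet$ is the symmetric algebra modulo $p$-th powers, and the piece $a=0$ is the quotient $E$. The strong slopes of $T^\bullet(F^\vee)$ are the numbers $-\sum_j a_j\lambda_j(F)$ with $0\le a_j<p$.

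**(F4)** A saturated subsheaf $S\subset\rho^*E$ descends to $X''$ if $\operatorname{Hom}(S\otimes F,\rho^*E/S)=0$. Indeed, $S$ is then preserved by the canonical $F$-connection.

**Lemma 2.1.** *Write $\lambda_j=\lambda_j(T_{X'})$ and suppose $\lambda_n\ge-C$, where $C>0$.*

1. *Suppose $\lambda_r>0$, and either $r=n$ or $\lambda_r-\lambda_{r+1}>C/p$. Then there is a foliation $F$ with strong slopes $\lambda_1,\dots,\lambda_r$, and $T_{X'}/F$ has the remaining ones.*
2. *If $E$ is semistable on $X'$, then $|\lambda_j(E)-\mu(E)|\le nC$ for all $j$.*

*Proof.* (1) The rank $r$ Harder–Narasimhan piece of $\mathrm{Fr}^{e*}T_{X'}$ descends through each Frobenius, by (F4) for the foliation $T_{X'}$. Call the result $F$. The bracket $\bigwedge^2F\to T_{X'}/F$ and the $p$-th power map $\mathrm{Fr}^*F\to T_{X'}/F$ vanish by comparing slopes.

(2) By (F3), $p\lambda_{\max}(\mathrm{Fr}_*G)\le\lambda_{\max}(G)+n(p-1)C$ for every $G$. Hence $\lambda_{\max}(\mathrm{Fr}^e_*G)\le p^{-e}\lambda_{\max}(G)+nC$. Take $G$ to be the last Harder–Narasimhan quotient of $\mathrm{Fr}^{e*}E$, with $e\gg0$. The nonzero map $E\to\mathrm{Fr}^e_*G$ gives $\mu(E)\le\lambda_{\min}(E)+nC$. Dualizing gives the other bound. ∎

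## 3. Algebraic leaves of bounded degree

Fix $0<c\le1$. For $1\le r\le n$ consider the condition
$$\lambda_r(T_X)\ge c\lambda_1(T_X),\quad\text{and either } r=n\text{ or }\lambda_{r+1}(T_X)\le\tfrac12\lambda_r(T_X).\tag{$*$}$$

**Proposition 3.1.** *There is $C=C(n,I,c)$ such that the following holds when $p>C$ and $(*)$ is satisfied. We have $\lambda_1(T_X)\le C$, and there is a field $\Bbbk\subset L\subset K$, with $K/L$ regular of transcendence degree $r$, having the properties below.*

*Put $K_l=LK^{p^l}$ and let $\pi_l:X\to X_l$ be the corresponding map. Let $F_l\subset T_{X_l}$ be the foliation of $L$-derivations, and put $Q_l=T_{X_l}/F_l$.*

1. *$\bigcap_lK_l=L$, and $\deg Q_0=\sum_{j>r}\lambda_j(T_X)$.*
2. *$\lambda_{\min}(F_l)\ge p^l/C$, and the strong slopes of $Q_l$ lie in $[-C,C]$.*
3. *For $k,t\ge0$, a subsheaf of $\pi_{l*}\mathcal O(kH)$ of slope at least $-t$ has rank at most $C(1+k+t)^r$.*

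We will use a remark from linear algebra. Let $K_l$ be decreasing fields with intersection $L$. A subspace of $K^N$ defined over every $K_l$ is defined over $L$, as its reduced echelon basis shows. Applying this to spaces of relations, finitely many $L$-independent elements of $K$ are $K_l$-independent for $l\gg0$.

*Proof.* Put $u=\lambda_1(T_X)$. Since $\deg T_X=1$, we have $u\ge1/n$ and $\lambda_{\min}(T_X)\ge-nu$. Set
$$\beta=\tfrac12(2n)^{-n},\quad C_0=2\,n!\,(2I/\beta)^n,\quad M=2C_0(n/c)^n,\quad B=(M+n+1)u.$$
We take $p$ large in terms of $n,c,M$. We first construct the $X_l$, and then identify $L$.

*Step 1: a tower of quotients.* Let $X_0=X$, and let $F_0$ be the rank $r$ foliation given by Lemma 2.1. Write $\lambda^l_j=\lambda_j(T_{X_l})$.

Suppose that $F_l$ has been constructed and carries the $r_l$ largest strong slopes of $T_{X_l}$. Suppose these are at least $cu$, and that those of $Q_l=T_{X_l}/F_l$ lie in $[-nu,B]$. Put $X_{l+1}=X_l/F_l$.

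By (F1) and (F2), $\lambda_n^{l+1}\ge-nu$, and $\sum_{i\ge j}\lambda_i^{l+1}\ge p\lambda_j^l-n^2u$ for $j\le r_l$. Therefore
$$\lambda_j^{l+1}\ge p\lambda_j^l/(2n)>B\qquad(j\le r_l).\tag{3.1}$$
Some open interval of length $u$ inside $(Mu,B)$ contains no $\lambda_j^{l+1}$. By Lemma 2.1, the slopes above this interval belong to a foliation $F_{l+1}$. Its rank satisfies $r_{l+1}\ge r_l$, and the construction continues.

The map $F_{l+1}\to\mathrm{Fr}^*F_l$ from (F2) is generically surjective. Otherwise its cokernel modulo torsion has degree at least $pcu$. But this sheaf is also the cokernel of $Q_l\to Q_{l+1}$ modulo torsion, so its degree is at most $nB+n^2u\le2nB$. This is impossible for large $p$.

If $r_{l+1}=r_l$, the map is therefore injective, and $\lambda_j^{l+1}\le p\lambda_j^l$ for $j\le r_l$. The differences sum to $\deg Q_{l+1}-\deg Q_l\le2nB$. Hence
$$\lambda_j^{l+1}\ge p\lambda_j^l-2nB\qquad(j\le r_l=r_{l+1}).\tag{3.2}$$

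Let $s=\max_l r_l$. For $j\le s$, let $l_j$ be the first level at which $r_l\ge j$. Put $\theta_j=cu$ for $j\le r$, and $\theta_j=Mu$ for $j>r$. Use (3.1) at the fewer than $n$ steps where the rank increases, and (3.2) at the other steps. By (3.1), the relative errors in (3.2) decrease geometrically and have sum at most $1/2$. We obtain
$$\lambda_j^l\ge\beta\theta_jp^{\,l-l_j}\qquad(l\ge l_j).\tag{3.3}$$

*Step 2: counting.* Put $\mathcal P_l=\pi_l^*\pi_{l*}\mathcal O(kH)$. Iterating (F3) gives a filtration of $\mathcal P_l$ whose list of strong slopes is
$$k-\sum_{i<l}\sum_{j\le r_i}a_{ij}\lambda_j^i,\qquad 0\le a_{ij}<p.\tag{3.4}$$
The integers $b_j=\sum_ia_{ij}p^{i-l_j}$ determine the digits $a_{ij}$. By (3.3), the corresponding entry is at most $k-\beta\sum_j\theta_jb_j$.

Thus all entries are at most $k$, and at most $\prod_j(1+2(k+t)/(\beta\theta_j))$ of them are at least $k-2(k+t)$. By (F1), a subsheaf of slope at least $-t$ has rank at most
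$$2\prod_{j\le s}\Bigl(1+\frac{2(k+t)}{\beta\theta_j}\Bigr).\tag{3.5}$$

*Step 3: the rank never increases.* Let $K_l=\Bbbk(X_l)$ and $L=\bigcap_l K_l$. Put $s'=\operatorname{trdeg}(K/L)$. We have
$$p^{r_0+\dots+r_{l-1}}=[K:K_l]\le[K:LK^{p^l}]=O(p^{ls'}),$$
so $s\le s'$.

Let $W$ be the closure of the image of $\operatorname{Spec}K$ in $X\times_\Bbbk L$. It is an $L$-variety with function field $K$. For large $k$ divisible by $I$, the $L$-span of $H^0(X,kH)$, taken among rational sections on $X$, is $H^0(W,kH)$. Its dimension is asymptotic to $(H^{s'}\cdot W)k^{s'}/s'!$, and $H^{s'}\cdot W\ge I^{-s'}$.

For $l\gg0$, this dimension is the rank of the subsheaf of $\pi_{l*}\mathcal O(kH)$ generated by global sections. That subsheaf has nonnegative slope. So (3.5) gives $s'=s$ and $\prod_{j\le s}\theta_j\le C_0$.

Every $\theta_j$ is at least $c/n$. If $s>r$, the product is at least $M(c/n)^n>C_0$. Hence $s=r$, and $(cu)^r\le C_0$ bounds $u$. The numerical assertions follow.

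*Step 4: regularity.* Each map $F_{l+1}\to\mathrm{Fr}^*F_l$ is now injective. By (F2) and Jacobson's correspondence, $K_{l+1}=K_{l+2}K_l^p$. Inductively, $K_1=K_lK^p$ for all $l\ge1$.

A $p$-basis $x_1,\dots,x_r$ of $K/K_1$ therefore generates $K$ over every $K_l$. Since $[K:K_l]=p^{rl}$, we get compatible isomorphisms
$$\overline K\otimes_{K_l}K\simeq\overline K[t_1,\dots,t_r]/(t_1^{p^l},\dots,t_r^{p^l}).$$
By the linear algebra remark, $\overline K\otimes_LK$ injects into the inverse limit $\overline K[[t_1,\dots,t_r]]$. It is thus a domain, so $K/L$ is regular. Consequently $[K:LK^{p^l}]=p^{rl}$, and $K_l=LK^{p^l}$. ∎

In Sections 4 and 5 we keep this setting. The constant $C$ may increase, but depends only on $n,I,c$. Thresholds implicit in "$k\gg0$" or "$q\gg0$" may depend on $X$.

## 4. Sections on the generic leaf

Let $R_k=(\Omega^n_{K/\Bbbk})^{\otimes(-k)}$ be the space of rational sections of $kH$. The Cartier operator gives surjections
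$$\operatorname{Tr}^e:R_{qk-1}\to R_{k-1},\qquad \operatorname{Tr}^e(g^qs)=g\operatorname{Tr}^e(s),\qquad q=p^e.$$
They take regular sections to regular sections.

A *space of weight $k$* is a nonzero finite-dimensional $L$-subspace $U\subset R_k$. Products of spaces mean spans of products. The image $\operatorname{Tr}^eU$ is again a finite-dimensional $L$-vector space. Put $E_k=L\cdot H^0(X,kH)$.

Let $U_{(l)}\subset\pi_{l*}\mathcal O(kH)$ be the saturated subsheaf with generic fibre $K_lU$. Define
$$\nu(U)=\inf_{l\ge1}\lambda_{\min}(U_{(l)}).$$

**Lemma 4.1.**

1. *$\nu(E_k)\ge0$ and $\nu(UV)\ge\nu(U)+\nu(V)$. For equal weights, $\nu(U+V)\ge\min(\nu(U),\nu(V))$.*
2. *If $U$ has weight $k\ge0$ and $\nu(U)\ge-t$, with $t\geq 0$, then $\dim_LU\le C(1+k+t)^r$.*
3. *If $\operatorname{Tr}^eU\ne0$, then $\nu(\operatorname{Tr}^eU)\ge p^{-e}\nu(U)-C$.*
4. *If $U$ has weight $p-1$ and $\operatorname{Tr}U\ne0$, then $\nu(U)\le(p-1)\deg Q_0$.*

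*Proof.* For (1), use the evident generically surjective maps. Part (2) is Proposition 3.1(3) for $l\gg0$.

For (3) it suffices to treat $e=1$ and sum a geometric series. The $p$-th power map $K_l\to K_{l+1}$ defines $\rho:X_{l+1}\to X_l$, and $\rho^*$ multiplies degrees by $p$. By (F2), $\rho$ is the quotient by a foliation whose pullback is $Q_l$. Thus (F3) gives
$$p\,\lambda_{\min}(\rho_*U_{(l+1)})\ge\nu(U)-n(p-1)C.$$
Since $K_{l+1}U=K_l^pU$, the trace maps $\rho_*U_{(l+1)}$ generically onto $(\operatorname{Tr}U)_{(l)}$. This proves (3).

For (4), let $H_1$ be the natural descent of $pH$ to $X_1$. The trace factors through the trace of $\pi_1$, which is a map
$$\pi_{1*}\mathcal O(K_X+pH)\to\mathcal O(K_{X_1}+H_1).$$
This map is therefore nonzero on $U_{(1)}$. By (F2), its target has degree
$$-1-(p-1)\deg F_0+p=(p-1)\deg Q_0.\qquad∎$$

For fixed $k$, let $\mathcal E_l$ be the torsion-free quotient of $H^0(X,kH)\otimes\mathcal O_{X_l}$ with generic fibre $E_k\otimes_LK_l$. These sheaves are compatible under pullback and have nonnegative degree. The natural map $\mathcal E_l\to\pi_{l*}\mathcal O(kH)$ is injective for $l\gg0$.

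**Lemma 4.2.** *If $r<n$ and $k\gg0$ is divisible by $I$, there is a space $S_0\subset E_k$ with $\nu(S_0)\ge k/(2n)$.*

*Proof.* Let $\mathcal W\subset X\times X$ be the closure of the image of $\operatorname{Spec}(K\otimes_LK)$. It is integral of dimension $n+r$, and symmetric in the two factors. Put
$$s_i=(\mathrm{pr}_1^*H)^i(\mathrm{pr}_2^*H)^{n+r-i}\cdot\mathcal W,\qquad v=H^r\cdot W.$$
Then $s_r=s_n=vH^n$. The sequence $(s_i)$ is log-concave by the Khovanskii–Teissier inequalities, so $s_{n-1}\ge vH^n$.

For $k\gg0$, Serre vanishing gives $\mathcal E_0=\mathrm{pr}_{1*}(\mathrm{pr}_2^*\mathcal O(kH)|_{\mathcal W})$. Riemann–Roch over a general complete intersection curve in $X$ gives
$$\operatorname{rk}\mathcal E_0=\frac{vk^r}{r!}+O(k^{r-1}),\qquad \deg\mathcal E_0=\frac{s_{n-1}k^{r+1}}{(r+1)!\,H^n}+O(k^r).$$
Hence $\mu(\mathcal E_0)\ge k/n-O(1)$.

Choose $l$ with $p^l/C>2nC$. Let $\mathcal S\subset\mathcal E_l$ be the maximal destabilizing subsheaf. By Lemma 2.1(2),
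$$\lambda_{\min}(\mathcal S)\ge\mu(\mathcal S)-nC,\qquad\lambda_{\max}(\mathcal E_l/\mathcal S)\le\mu(\mathcal S)+nC.$$
By (F4), $\mathcal S$ descends successively to every $X_j$ with $j\ge l$. Its generic fibre therefore comes from an $L$-subspace $S_0\subset E_k$, and $\nu(S_0)\ge\mu(\mathcal E_0)-nC$. ∎

## 5. Sections of bounded weight

We use the linear Kneser theorem of Bachoc–Serra–Zémor [BSZ]. For nonzero finite-dimensional subspaces $A,B$ of an arbitrary field extension,
$$\dim AB\ge\dim A+\dim B-\dim\{z:zAB\subset AB\}.$$

**Lemma 5.1.** *There is an integer $b_0=b_0(n,I,c)$ such that, for every $q\gg0$, some $k\le b_0q$ satisfies $K^qE_k=R_k$.*

*Proof.* Write $q=p^l$. Let $k$ be the largest multiple of $I$ not exceeding $q/(2C)$. Embed $\mathcal E_0$ in $\mathcal P_j$ for some $j\gg l$.

By (3.4), $\lambda_{\max}(\mathcal P_l)\le k$, and the kernel of $\mathcal P_j\to\mathcal P_l$ has strong slopes at most $k-q/C\le-k$. Since $\deg\mathcal E_0\ge0$, the image of $\mathcal E_0$ in $\mathcal P_l$ has at least half the rank of $\mathcal E_0$. Thus
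$$\dim_{K_l}K_lE_k\ge\tfrac12\dim_LE_k\ge\delta q^r=\delta[K:K_l],$$
where $\delta>0$ depends only on $n,I,c$.

Divide $K_lE_k$ by a nonzero section. We get a $K_l$-subspace $A\subset K$ which contains $1$ and generates $K$ as a field, because $kH$ is very ample.

Suppose $A^j\ne K$, and let $\Sigma$ be the stabilizer field of $A^j$. Then $\Sigma\ne K$, so $\dim_\Sigma\Sigma A\ge2$. Each $\Sigma A^i$ with $i\le j$ has stabilizer $\Sigma$. Kneser's theorem over $\Sigma$ gives
$$\dim_\Sigma A^j\ge1+j(\dim_\Sigma\Sigma A-1)\ge\tfrac j2\dim_\Sigma\Sigma A.$$
Hence $j\le2/\delta$. For $j>2/\delta$ we conclude that $K^qE_{jk}=K_lE_{jk}=R_{jk}$. ∎

Put $b=3b_0$.

**Lemma 5.2.** *There is a space $V$ of weight $b$, with $\nu(V)\ge-C$, containing nonzero elements $s_0,s_0x_1,\dots,s_0x_r$, where $x_1,\dots,x_r$ is a separating transcendence basis of $K/L$.*

*Proof.* For $q=p^e\gg0$ put $V=\operatorname{Tr}^eE_{(b+1)q-1}$. By Lemma 5.1 there are an $L$-subspace $A\subset K$ and a nonzero section $\theta$ with
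$$1\in A,\qquad K^qA=K,\qquad A^3\theta\subset E_{(b+1)q-1}.$$
Indeed, take $A=E_k/s$ and $\theta=s^3s'$, with nonzero $s\in E_k$ and $s'\in E_{(b+1)q-1-3k}$. In particular $V\neq0$, and Lemma 4.1 bounds $\nu(V)$.

Fix $0\ne s_0\in V$. Then $t(g)=(\operatorname{Tr}^e(g\theta)/s_0)^q$ is a nonzero $K^q$-linear form on $K$. So the pairing $t(gg')$ is nondegenerate.

Suppose a derivation $\xi$ of $K$ kills $V/s_0$. The derivation $\xi'(g^q)=\xi(g)^q$ of $K^q$ then kills $t(A^3)$. Choose a $K^q$-basis $(e_i)$ of $K$ inside $A$. Its structure constants are rational expressions in the $t(e_ie_j)$ and $t(e_ie_je_h)$, so $\xi'$ kills them. It follows that
$$\sum a_ie_i\mapsto\sum\xi'(a_i)e_i$$
is a derivation of $K$. Every derivation of $K$ is $K^q$-linear. Hence $\xi'=0$, and so $\xi=0$.

Thus the differentials of $V/s_0$ span $\Omega_{K/\Bbbk}$. Choose the $x_j$ among these functions so that the $dx_j$ form a basis of $\Omega_{K/L}$. ∎

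Choose a separating transcendence basis $z_1,\dots,z_{n-r}$ of $L/\Bbbk$. Put
$$\omega=dx_1\wedge\dots\wedge dx_r\wedge dz_1\wedge\dots\wedge dz_{n-r}.$$
From now on **we identify $R_k$ with $K$** by $s\mapsto s\omega^k$. Each space keeps its assigned weight.

For a divisorial valuation $v=\operatorname{ord}_E$, put $A_\omega(v)=1+\operatorname{ord}_E\omega$ and $v(U)=\min_{g\in U}v(g)$. The log discrepancy of $v$ over $X$ satisfies
$$A_X(v)=A_\omega(v)-v(\operatorname{div}_X\omega)\ge1/I.$$
Call a space *birational* if the ratios of its elements generate $K$ over $L$.

**Proposition 5.3.** *The following spaces exist.*

1. *A space $J$ of weight $(r+1)b-1$, containing $s_0^{r+1}$, with $\nu(J)\ge-C$.*
2. *For each positive multiple $m$ of $I$, a space $U_m$ of weight $k_m=m+(r+1)b-1$, with $\nu(U_m)\ge-C$. The space $N=VU_I$ is birational. Moreover, put $U_m'=s_0^{-r-1}U_m\prod_j(L+Lx_j)$. Then every $v=\operatorname{ord}_E$ trivial on $L$ satisfies*
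$$A_\omega(v)-v(U'_m)/m\ge1/I.\tag{5.1}$$
3. *If $r<n$, a birational space $S$ of positive weight at most $C$, with $\nu(S)\ge1$.*

*If $r=n$, then $V$, $J$ and $U_m$ consist of global sections on $X$.*

*Proof.* (1) For $l\ge1$ consider the Wronskian
$$V_{(l)}^{\otimes(r+1)}\otimes\det Q_l^\vee\to\pi_{l*}\mathcal O\bigl(((r+1)b-1)H\bigr).$$
In a local trivialization it is
$$(f_0,\dots,f_r,\eta)\mapsto\sum_i(-1)^if_i\,df_0\wedge\dots\wedge\widehat{df_i}\wedge\dots\wedge df_r\wedge\eta.$$
The line $\det Q_l^\vee$ is generically spanned by $dz_1\wedge\dots\wedge dz_{n-r}$. The map is $\mathcal O_{X_l}$-linear because $dg\wedge\eta=0$ for $g\in K_l$.

Let $J$ be the $L$-span of the values with $f_i\in V$ and $\eta=dz_1\wedge\dots\wedge dz_{n-r}$. Then $\nu(J)\ge(r+1)\nu(V)-nC$. The tuple $(s_0,s_0x_1,\dots,s_0x_r)$ gives the element $s_0^{r+1}$.

(2) Choose $q=p^e$ with $mqH$ very ample, and put
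$$U_m=\operatorname{Tr}^e\bigl(E_{mq}\,J\,V^{(r+1)(q-1)}\bigr).$$
Lemma 4.1 bounds $\nu(U_m)$ from below, independently of $m$. With $y=(x,z)$, every $g\in K$ has the expansion
$$g=\sum_{0\le a_j<q}y^a\,\operatorname{Tr}^e(y^{q-1-a}g)^q.\tag{5.2}$$
If $g\in E_{mq}$, all the traces in (5.2) lie in $s_0^{-r-1}U_m$. Since $E_{mq}$ is birational, so is $VU_m$.

Now choose a global section $g$ generating $\mathcal O(mqH)$ at the centre of $v$. Then (5.2) gives
$$mq\bigl(A_\omega(v)-A_X(v)\bigr)=v(g)\ge q\,v(U'_m).$$
This proves (5.1).

(3) Let $m'$ be a positive multiple of $I$. For $q\gg0$, take $S_0\subset E_{m'q}$ from Lemma 4.2, and put
$$S=N\cdot\operatorname{Tr}^e(S_0E_{(b+1)q-1}).$$
The trace is nonzero because $E_{(b+1)q-1}$ spans $K$ over $K^q$. We have $\nu(S)\ge m'/(2n)-C$, so a bounded $m'$ suffices.

If $r=n$, then $L=\Bbbk$. Products, Wronskians and traces of global sections are global sections. ∎

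## 6. Passage to characteristic zero

Consider a sequence of varieties $X$ satisfying $(*)$, with $n,I,c,r$ fixed and $p\to\infty$. We suppress the index of the sequence. Fix a nonprincipal ultrafilter. Assertions about the sequence are meant for almost all indices with respect to it. In particular, bounded integers may be treated as constant.

The ultraproduct $\kappa$ of the fields $L$ has characteristic zero. We use the standard correspondence between bounded sequences and objects over $\kappa$.

- Geometrically integral subvarieties of bounded degree in a fixed projective space have finitely many Hilbert polynomials, independently of the field [Kl, 6.11]. A sequence of them therefore has a *limit* over $\kappa$. On a sequence of smooth projective varieties with a limit, effective divisors of bounded degree have limits. So do spaces of functions whose polar divisors have bounded degree.
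- Conversely, finite data over $\kappa$ spread out over a finitely generated ring $\Lambda\subset\kappa$. This inclusion is represented by maps $\Lambda\to L$. Any property that holds over a dense open subset of $\operatorname{Spec}\Lambda$ holds for almost all indices.

Apply Lemma 4.1(2) to the powers of $N$. It shows that $N$ defines a projective model of $K/L$ of bounded degree and embedding dimension. Let $Y_\infty$ be a resolution of the limit. It spreads out to smooth projective $L$-varieties $Y$ with function field $K$.

We measure degrees on $Y$ with a very ample divisor $A$ spread out from $Y_\infty$. We may replace $Y_\infty$ by any higher smooth projective model.

**Lemma 6.1.** *There is a constant $C'$, independent of the index, with the following property. A space $U$ of weight $k\ge1$ with $\nu(U)\ge-t$, $t\geq0$, lies in $H^0(Y,D)$ for an effective divisor $D$ of degree at most $C'(k+t)$.*

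*Proof.* Let $P$ be a space of functions defining the embedding by $A$. Since $N$ is birational, $gP\subset N^e$ for a fixed $e$ and some $g\ne0$. The space $\widetilde U=UJ^k+V^{(r+1)k}$ has weight $(r+1)bk$ and contains $s_0^{(r+1)k}(L+U)$. With $a=\lceil k+t\rceil$, Lemma 4.1 gives
$$\dim_L\bigl(P^a(L+U)\bigr)^j\le\dim_L(N^{ea}\widetilde U)^j\le C''(aj)^r\qquad(j\ge1).$$

Let $D$ be the polar divisor of $L+U$, and let $\overline D$ be the moving part on the blow-up of its base ideal. The left side is asymptotic to $(aA+\overline D)^rj^r/r!$. Finally, $(aA+\overline D)^r\ge ra^{r-1}A^{r-1}\cdot D$. ∎

Thus $s_0$, the $x_j$, and each space in Proposition 5.3 have limits. We denote them by the same letters. The polar divisor of $U'_m$ has degree at most $dm$, with $d$ independent of $m$.

On $Y_\infty$ write $\omega=dx_1\wedge\dots\wedge dx_r$. **Inequality (5.1) holds for every prime divisor over $Y_\infty$.** To see this, realize the divisor on a smooth model and spread it out. On a model smooth over $L$, the order of the relative form $dx$ equals the order of the absolute form $dx\wedge dz$.

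The next lemma is proved in Section 9.

**Lemma 6.2** (cf. [Jo], [BDY]). *Let $Z$ be a smooth, geometrically integral, polarized projective variety over a field of characteristic zero. Fix a nonzero rational top form $\omega$, a nonzero rational function $h$, and $d,\epsilon>0$. There is $\gamma>0$ with the following property.*

*Let $m\geq1$ and $0\ne U\subset H^0(Z,D)$, where $D\ge0$ and $\deg D\le dm$. Put $a(v)=A_\omega(v)-v(U)/m$. If $a(\operatorname{ord}_E)\ge\epsilon$ for every prime divisor $E$ over $Z$, then $a(v)\ge\gamma|v(h)|$ for every divisorial $v$.*

**Corollary 6.3.** *Let $P$ be $N$ or $S$, and let $k_P$ be its weight. There is a rational $\delta\in(0,1/k_P)$ such that, for all large $m$ divisible by $I$, and with $\alpha=(1-\delta k_P)/k_m$,*
$$A_\omega(v)>\alpha\,v(U_m)+\delta\,v(P)\tag{6.1}$$
*for every divisorial valuation $v$ over $Y_\infty$.*

*Proof.* Fix $0\ne s\in P$. Put
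$$\sigma(v)=|v(s)|+|v(s_0)|+\sum_j|v(x_j)|,\qquad a_m(v)=A_\omega(v)-v(U_m')/m.$$
By (5.1) and Lemma 6.2, $a_m>0$ and $a_m\ge\gamma\sigma$, with $\gamma>0$ independent of $m$.

The form $\omega/\prod x_j$ has at most simple poles on every model, so $A_\omega\ge-\sigma$. Also $v(U_m)\le v(U'_m)+(r+1)\sigma(v)$ and $v(P)\le\sigma(v)$. The left side of (6.1) minus the right side is therefore at least
$$\alpha m\,a_m-\bigl(1-\alpha m+(r+1)\alpha+\delta\bigr)\sigma.$$
As $m\to\infty$ we have $\alpha\to0$ and $\alpha m\to1-\delta k_P$. So this expression is positive if $\delta$ is small and $m$ is large. ∎

## 7. The gap theorem

We use Hara's criterion [Ha, Proposition 3.6], in Serre-dual form. Let $Z$ be smooth and projective of dimension $r$ over a perfect field of characteristic $p$. Let $\Delta$ be a $\mathbb Q$-divisor whose fractional part is supported on a reduced simple normal crossing (snc) divisor $E$. Then
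$$\operatorname{Tr}:H^0(K_Z+\lceil p\Delta\rceil)\to H^0(K_Z+\lceil\Delta\rceil)\tag{7.1}$$
is surjective if, for all $i>0$,
$$H^{r-1-i}\bigl(\Omega^i(\log E)(-\lceil\Delta\rceil)\bigr)=0,\qquad H^{r-i}\bigl(\Omega^i(\log E)(-\lceil p\Delta\rceil)\bigr)=0.$$

Suppose $(Z,E,\Delta)$ is spread out from characteristic zero, with $\Delta$ ample. Then these conditions hold on all geometric fibres of large characteristic over a dense open subset of the base. The first follows from logarithmic Akizuki–Nakano vanishing [Ha, Corollary 3.8] and semicontinuity. The second follows from Serre duality and relative Serre vanishing.

**Lemma 7.1.** *Assume (6.1). Let $g$ be a fixed power of $s_0$. Let $n_1,n_2$ be sequences of integers with $n_1-\alpha p$ and $n_2-\delta p$ bounded. Then $\operatorname{Tr}(gU_m^{n_1}P^{n_2})\ne0$.*

Here the trace of a function $f$ means $\operatorname{Tr}(f\omega)/\omega$, in accordance with our identifications.

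*Proof.* Pass to a higher model $Y_\infty$ on which $U_m$ and $P$ generate invertible sheaves $\mathcal O(D_1)$ and $\mathcal O(D_2)$. The ring $\bigoplus_{i,j\ge0} H^0(iD_1+jD_2)$ is finite over $\bigoplus_{i,j\ge0} U_m^iP^j$. The two rings have the same fraction field because $P$ is birational. A nonzero bihomogeneous element $f$ of the conductor satisfies
$$f\cdot H^0(iD_1+jD_2)\subset U_m^{i+e_1}P^{j+e_2}\qquad(i,j\ge0)\tag{7.2}$$
for fixed $e_1,e_2$. These inclusions spread out simultaneously, by generic freeness applied to the finitely generated bigraded cohomology modules.

Take $K_{Y_\infty}=\operatorname{div}\omega$. The divisor $\alpha D_1+\delta D_2$ is nef and big. After a further blow-up, Kodaira's lemma gives an effective $\mathbb Q$-divisor $B$ such that
$$\Delta=\alpha D_1+\delta D_2-B$$
is ample. We can arrange that the support of $B$ is snc and contains the supports of $D_1$, $D_2$, $K_{Y_\infty}$ and $\operatorname{div}(fg)$.

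By (6.1), every coefficient of $K_{Y_\infty}+\alpha D_1+\delta D_2$ exceeds $-1$. Replacing $B$ by a small multiple, we get $K_{Y_\infty}+\lceil\Delta\rceil\ge0$.

Hence (7.1) is nonzero on $Y_{\overline L}$. So some $\theta\in H^0(Y,K_Y+\lceil p\Delta\rceil)$ has a nonzero coefficient of $(x_1\cdots x_r)^{p-1}$ in its expansion over $LK^p$. By (5.2), this means $\operatorname{Tr}(L\theta)\ne0$.

For large $p$, the term $pB$ absorbs all bounded errors, so
$$K_Y+\lceil p\Delta\rceil\le(n_1-e_1)D_1+(n_2-e_2)D_2-\operatorname{div}(fg).$$
By (7.2), $L\theta\subset gU_m^{n_1}P^{n_2}$. ∎

**Theorem 7.2.** *Given $n,I,c$, there are $\gamma>0$ and $p_1$ such that, if $p>p_1$ and $(*)$ holds with $r<n$, then*
$$\sum_{j>r}\lambda_j(T_X)\ge\gamma.$$

*Proof.* Otherwise there is a sequence as in Section 6 with $\limsup\deg Q_0\le0$. Apply Corollary 6.3 with $P=S$. Choose $m$ so large that $C\alpha<\delta/2$.

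The weights $b$ and $(r+1)b-1$ of $V$ and $J$ are coprime. Put $n_1=\lfloor\alpha p\rfloor-e$ and $n_2=\lfloor\delta p\rfloor$, where $e$ is a large fixed integer. Then $p-1-n_1k_m-n_2k_S$ is bounded. It is also large enough to be the weight of some $V^iJ^j$, with $i,j\ge0$ bounded. Thus
$$U=V^iJ^jU_m^{n_1}S^{n_2}$$
has weight $p-1$.

The space $V^iJ^j$ contains a power of $s_0$, so $\operatorname{Tr}U\ne0$ by Lemma 7.1. Lemma 4.1 now gives
$$(p-1)\deg Q_0\ge\nu(U)\ge n_2-Cn_1-O(1)\ge\delta p/2-O(1).$$
This is a contradiction. ∎

**Corollary 7.3.** *For $p$ large in terms of $n,I$, condition $(*)$ holds with $r=n$ and some $c=c(n,I)>0$. Moreover, $H^n$ is bounded in terms of $n,I$.*

*Proof.* Write $\lambda_j=\lambda_j(T_X)$. We find constants $c_r>0$ with $\lambda_r\ge c_r\lambda_1$ by induction, starting from $c_1=1$.

Let $r<n$. If $\lambda_{r+1}>\lambda_r/2$, then $\lambda_{r+1}\geq c_r\lambda_1/2$. Otherwise $(*)$ holds with $c=c_r$. Then Theorem 7.2 and Proposition 3.1 give $\lambda_{r+1}\ge\gamma/n\ge\gamma\lambda_1/(nC)$. This completes the induction.

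For $r=n$ we have $L=\Bbbk$, and Lemma 4.1 gives $h^0(X,kH)\le C(1+k)^n$. ∎

## 8. Boundedness

*Proof of Theorem 1.1.* It remains to find a uniform very ample multiple of $H$. Suppose there is none. Then there is a sequence whose $i$-th member has $p>i$ and for which $i!\,H$ is not very ample. By Corollary 7.3 we may apply Section 6 with $r=n$ and $L=\Bbbk$. Represent $H$ by $-\operatorname{div}_X\omega$, and all canonical divisors by $\omega$.

*Step 1: a sub-klt pair.* Apply Corollary 6.3 with $P=N$. For a fixed, sufficiently divisible $k$, put $U=U_m^{k\alpha}N^{k\delta}$. This is a birational subspace of $H^0(X,kH)$, and $A_\omega(v)>v(U)/k$ over $Y_\infty$.

Choose $Y_\infty$ so that $U$ generates an invertible sheaf $\mathcal O(M)$. We also write $M$ for its pullbacks. Put $B=-K_{Y_\infty}-M/k$. The log discrepancies of $(Y_\infty,B)$ are $A_\omega(v)-v(U)/k$, so this pair is sub-klt.

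*Step 2: the fixed part.* For a prime divisor over $X$, with valuation $v$, put
$$\varphi(v)=v(H)+v(U)/k\ \in\ \tfrac1k\mathbb Z_{\ge0}.$$
On a model $Y'$ of $K$, let $H_{Y'}$ and $\Phi_{Y'}$ be the divisors with coefficients $v(H)$ and $\varphi(v)$. Thus $\Phi_Y=H_Y-M/k$.

Apply Lemma 6.1 to $E_j$, with $jH$ very ample. It gives $\deg H_Y\le C'$. Hence $k\Phi_Y$ is an effective integral divisor of bounded degree, and $\Phi_Y$ has a limit $\Phi$. Since $H$ is nef, the negativity lemma gives $\varphi(v)\le v(\Phi_Y)$ for all $v$.

Choose a rational $t>0$ such that $(Y_\infty,B+t\Phi)$ is sub-klt. Choose a log resolution $Y'_\infty$ on which the positive part of the crepant boundary has smooth support [KM, Proposition 2.36]. Spread it out to $Y'$.

The divisor $\Phi_{Y'}$ lies between $0$ and the pullback of $\Phi_Y$, so it too has a limit. The divisor
$$\Theta=-K_{Y'}-M/k+t\Phi_{Y'}$$
is at most the crepant boundary. So its positive part $\Theta^+$ has smooth support and coefficients less than $1$. Put
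$$D=K_{Y'}+\Theta^++(1+t)M/k=tH_{Y'}+\Theta^-.$$

*Step 3: the section ring.* We claim that
$$H^0(Y',jD)=H^0(X,jtH)\tag{8.1}$$
whenever $jD$ is integral and $jt$ is a positive multiple of $I$. The inclusion $\supset$ holds because $\Theta^-\geq 0$.

For the other inclusion it suffices to show $v(D)\le t\,v(H)$ for every prime divisor $E$ on $X$, where $v=\operatorname{ord}_E$. Since $A_\omega(v)=1-v(H)$, we have
$$v(D)-t\,v(H)=1-A_{Y',\Theta^+}(v)-(1+t)\varphi(v).$$
If $E$ is exceptional over $Y'$, then $A_{Y',\Theta^+}(v)\ge1$, so the right side is nonpositive. If $E$ is a divisor on $Y'$, its coefficient in $\Theta$ is $(1+t)\varphi(v)\ge0$, so the right side is zero. This proves (8.1).

*Step 4: finite generation.* In the limit, $D\ge tM/k$ is big. Since $M$ is free, $D$ is $\mathbb Q$-linearly equivalent to the log canonical divisor of a klt pair. By [BCHM], it has a log canonical model $Z_\infty$.

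So for some fixed, sufficiently divisible $j$ the following holds on a common resolution. The pullback of $jD$ is linearly equivalent to the pullback of a very ample divisor $A_Z$ on $Z_\infty$, plus an effective divisor exceptional over $Z_\infty$.

This is finite data, and it spreads out to normal varieties $Z$. By (8.1), the section rings of $(X,jtH)$ and $(Z,A_Z)$ are isomorphic. Thus $X\simeq Z$ and $jtH$ is very ample, for almost all indices. Since $jt$ divides $i!$ for large $i$, this is a contradiction.

The last assertion of the theorem follows from [Kl, 6.11]. ∎

*Proof of Corollary 1.2.* By Theorem 1.1, the varieties in question are geometric fibres of a smooth Fano family over a scheme of finite type over $\mathbb Z$. We may take an open subset of a finite union of Hilbert schemes as the base.

By Noetherian induction, we can discard finitely many primes and stratify the base so that:

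- each stratum is smooth over $\mathbb Z$;
- the geometric fibres are separably rationally connected, by [KMM] and openness of this property;
- the geometric fibres of positive characteristic are Frobenius split, by (7.1) with $\Delta=-K$.

By smoothness, a $\Bbbk$-point of a stratum lifts to $W(\Bbbk)$. The vanishing theorem then follows from Deligne–Illusie [DI] for $p>n$. ∎

## 9. Proof of Lemma 6.2

The notation in this section is independent of the rest of the paper. The hypothesis can be checked on a log resolution, so we may assume that the ground field $\kappa$ is algebraically closed.

We allow positive rational multiples of the valuations $\operatorname{ord}_E$, and extend $A_\omega$ homogeneously. We call $\operatorname{ord}_E$ itself *primitive*. In characteristic zero, $A_\omega(v)$ does not change when $v$ is extended to a finite extension of the function field.

A function on valuations of $\kappa(x_1,\dots,x_r)$ has *degree at most $d$* if it has the form
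$$v\mapsto\frac1N\min_{f\in\Sigma}v(f),$$
where $\Sigma$ is a finite set of nonzero polynomials of degree at most $dN$.

We may equally allow a finite Galois-stable set $\Sigma$ of algebraic functions of degree at most $dN$. Here an algebraic function has degree at most $t$ if it satisfies an equation $T^e+c_1T^{e-1}+\dots+c_e=0$ with polynomials $c_i$ of degree at most $it$. Indeed, $\min_{f\in\Sigma}v(f)=\min_i v(e_i)/i$, where the $e_i$ are the elementary symmetric functions of $\Sigma$.

Put $\tau(v)=\max(0,-v(x_1),\dots,-v(x_r))$, and write $A=A_{dx_1\wedge\dots\wedge dx_r}$.

**Claim.** *Let $a=A+\varphi^--\varphi^+$, where $\varphi^\pm$ have degree at most $d$. If $a\ge\epsilon$ on primitive valuations, then $a\ge\gamma\tau$ for some $\gamma=\gamma(r,d,\epsilon)>0$.*

*The Claim implies the lemma.* Choose a finite morphism $Z\to\mathbb P^r$, of degree $e$, such that $h$ and $h^{-1}$ are regular over $\mathbb A^r$. Their integral equations bound $|v(h)|$ by a fixed multiple of $\tau(v)$.

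Clear the denominators of $U$ and of $\omega/dx$ by polynomials. This writes $a=A+\psi^--\psi^+$, where the $\psi^\pm$ are defined by sets of algebraic functions of bounded normalized degree. For a valuation $w$ of $\kappa(x)$, the minimum of $a$ over the extensions of $w$ is
$$A+\min_\sigma\Bigl(\psi^-_\sigma+\sum_{\sigma'\ne\sigma}\psi^+_{\sigma'}\Bigr)-\sum_\sigma\psi^+_\sigma.$$
Here $\sigma$ runs over the $e$ embeddings of $\kappa(Z)$ in an algebraic closure of $\kappa(x)$. This function has the form required in the Claim, and it is at least $\epsilon/e$ on primitive valuations. The lemma follows.

*Proof of the Claim.* We use induction on $r$. For $r=1$, only multiples of $\operatorname{ord}_\infty$ have $\tau>0$, so $\gamma=\epsilon$ works.

Let $r\ge2$, and fix $v$ with $\tau(v)>0$. We may assume that $\epsilon\le1/2$, that $d$ is a positive integer, and that $\varphi^\pm$ have a common denominator $N\ge2$.

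*Step 1: single polynomials.* Replace $\Sigma^-$ by one member $f^-$ of least $v$-value. Replace $\Sigma^+$ by a general linear combination $f^+$ of its members. This preserves $a(v)$. It also preserves the bound $a\ge\epsilon$, by Bertini's theorem on a log resolution and the inequality $1/N\le1-\epsilon$.

Cancel the common factors of $f^+$ and $f^-$. Since $a>0$, every irreducible factor of $f^+$ now has multiplicity less than $N$. After a general linear change of coordinates, the $f^\pm$ are monic in $x_r$ up to scalars, and $v(x_1)=-\tau(v)$.

Let $\Omega$ be an algebraic closure of $\kappa(x_1,\dots,x_{r-1})$. The roots of $f^\pm$ in $\Omega$ are algebraic functions of degree at most $1$. We always count them with multiplicity. The restriction $w_0$ of $v$ to $\kappa(x_1,\dots,x_{r-1})$ is divisorial, and $\tau(w_0)=\tau(v)$.

*Step 2: minimizing over a fibre.* Let $w$ be a divisorial valuation of $\kappa(x_1,\dots,x_{r-1})$, extended to $\Omega$. Its divisorial extensions to $\kappa(x)$ are the Gauss valuations $w_{z,\rho}$ that give $x_r-z$ the value $\rho$, where $z\in\Omega$ and $\rho\in\mathbb Q$. They satisfy
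$$A(w_{z,\rho})=A(w)+\rho,\qquad w_{z,\rho}(f^\pm)=\sum_{f^\pm(y)=0}\min\bigl(\rho,w(z-y)\bigr).$$
To minimize $a(w_{z,\rho})$, it suffices to take $z$ among the roots of $f^+f^-$. For each such $z$ the function of $\rho$ is positive and piecewise linear. So the minimum $a_*(w)$ is attained.

Let $D=\{y:w(y-z)\ge\rho\}$ be a minimizing disc, and put $D_z^\circ=\{y:w(y-z)>\rho\}$. Let $n^\pm$ count the roots of $f^\pm$ in a set. The two one-sided derivatives in $\rho$ give, for every $z\in D$,
$$n^+(D_z^\circ)\le N+n^-(D)\le n^+(D).\tag{9.1}$$

*Step 3: a lower bound for $a_*$.* Suppose $w$ is primitive. By (9.1), $D$ contains at least $N$ roots of $f^+$. So $D$ has at most $d$ conjugates under the decomposition group of $w$.

The average $z$ of these roots lies in $D$, because the residue characteristic is zero. It has degree at most $d$ over the henselization. Hence its ramification index $e$ is at most $d$.

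Put $Q=\lceil2d(d+1)/\epsilon\rceil$. By Dirichlet's theorem there are $1\le j\le Q$ and $\rho'\in\frac1j\mathbb Z$ with $|\rho-\rho'|\le1/(jQ)$. The valuation $ej\,w_{z,\rho'}$ is integer-valued on $\kappa(x)$. The function $\rho\mapsto a(w_{z,\rho})$ is $(d+1)$-Lipschitz. Therefore
$$\epsilon\le ej\,a(w_{z,\rho'})\le dQ\,a_*(w)+d(d+1)/Q.$$
Thus $a_*(w)\ge\epsilon':=\epsilon/(2dQ)$.

*Step 4: a function of bounded degree on the base.* For $f=f^\pm$, let $\Psi_j(f,z)(w)$ be the sum of the $\deg f-j$ smallest numbers $w(z-y)$, as $y$ runs over the roots of $f$. Then
$$w_{z,\rho}(f)\le j\rho+\Psi_j(f,z)(w).\tag{9.2}$$
Equality holds when $j$ lies between the numbers of roots in the open and closed discs defined by $(z,\rho)$.

Let $D_0$ be a minimizing disc over $w_0$, and put $k=n^-(D_0)$. For each root $z$ of $f^+$ define
$$a_z=A+\frac1N\bigl(\Psi_k(f^-,z)-\Psi_{N+k}(f^+,z)\bigr).$$
This is finite by Step 1. For any $w$, take $\rho$ to be the $(N+k)$-th largest of the numbers $w(z-y)$ with $f^+(y)=0$. Then (9.2) gives
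$$a_z(w)\ge a(w_{z,\rho})\ge a_*(w).$$
If $z\in D_0$, then (9.1) and (9.2) give $a_z(w_0)=a_*(w_0)$.

Define $a'=\min_T\frac1N\sum_{z\in T}a_z$, where $T$ runs over all collections of $N$ roots of $f^+$. Then $a'\ge a_*$. Equality holds at $w_0$, because $D_0$ contains at least $N$ roots.

Moreover $a'=A+\chi^--\chi^+$, where
$$\chi^+=\frac1{N^2}\sum_z\Psi_{N+k}(f^+,z),$$
$$\chi^-=\frac1{N^2}\min_T\Bigl(\sum_{z\in T}\Psi_k(f^-,z)+\sum_{z\notin T}\Psi_{N+k}(f^+,z)\Bigr).$$
Each of $N^2\chi^\pm$ is the least value on a Galois-stable set of products of at most $(dN)^2$ differences of roots. So $\chi^\pm$ have degree at most $d^2$.

By Step 3, the induction hypothesis applies to $a'$. We conclude that
$$a(v)\ge a_*(w_0)=a'(w_0)\ge\gamma(r-1,d^2,\epsilon')\,\tau(v).\qquad∎$$

## References

- [Al] V. Alexeev, *Boundedness and $K^2$ for log surfaces*, Internat. J. Math. 5 (1994).
- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
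- [BDY] P. Bie, P. Du, Z. Yu, *Sharp polynomial upper bounds for anticanonical volumes*, arXiv:2610.10537.
- [Bi] C. Birkar, *Singularities of linear systems and boundedness of Fano varieties*, Ann. of Math. 193 (2021).
- [BSZ] C. Bachoc, O. Serra, G. Zémor, *Revisiting Kneser's theorem for field extensions*, Combinatorica 38 (2018); arXiv:1510.01354.
- [CP] F. Campana, M. Păun, *Foliations with positive slopes and birational stability of orbifold cotangent bundles*, Publ. Math. IHÉS 129 (2019).
- [DI] P. Deligne, L. Illusie, *Relèvements modulo $p^2$ et décomposition du complexe de de Rham*, Invent. Math. 89 (1987).
- [Ek] T. Ekedahl, *Foliations and inseparable morphisms*, Proc. Sympos. Pure Math. 46, Part 2 (1987).
- [Ha] N. Hara, *A characterization of rational singularities in terms of injectivity of Frobenius maps*, Amer. J. Math. 120 (1998).
- [HJ] C. Hacon, C. Jiang, *On Fujita invariants of subvarieties of a uniruled variety*, Algebr. Geom. 4 (2017).
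- [HMX] C. Hacon, J. McKernan, C. Xu, *ACC for log canonical thresholds*, Ann. of Math. 180 (2014).
- [Ji] X. Jiang, *Boundedness and Kawamata–Viehweg vanishing for threefolds of Fano type in large characteristic*, arXiv:2611.32354.
- [Jo] Jiao, arXiv:2610.05638, as presented in [BDY].
- [Kl] S. Kleiman, *Les théorèmes de finitude pour le foncteur de Picard*, SGA 6, Exposé XIII.
- [KM] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge Univ. Press, 1998.
- [KMM] J. Kollár, Y. Miyaoka, S. Mori, *Rational connectedness and boundedness of Fano manifolds*, J. Differential Geom. 36 (1992).
- [KT] T. Kawakami, H. Tanaka, *Liftability and vanishing theorems for Fano threefolds in positive characteristic I, II*, arXiv:2503.10236, arXiv:2404.04764.
- [La] A. Langer, *Semistable sheaves in positive characteristic*, Ann. of Math. 159 (2004).
- [Li] J. Liu, *Boundedness of Fano threefolds in large characteristic I–III*, preprints, November 2026, as reported in [Ji].
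- [RC] Z. Ran, H. Clemens, *A new method in Fano geometry*, Internat. Math. Res. Notices (2000).
- [Sh] M. Shen, *Foliations and rational connectedness in positive characteristic*, J. Algebraic Geom. 19 (2010).
- [Ta] H. Tanaka, *105 families of Fano threefolds in positive characteristic*, arXiv:2609.27942.
- [To] B. Totaro, *The failure of Kodaira vanishing for Fano varieties, and terminal singularities that are not Cohen–Macaulay*, J. Algebraic Geom. 28 (2019).
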